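\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[hyperfootnotes=false]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\del}{\partial}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\begin{frontmatter}

\title{A stabilization result for the vanishing of $\mathbb{Z}_2$-harmonic 1-forms on closed 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to blow-up, which closed oriented 4-manifolds carry a non-zero $\Z_2$-harmonic 1-form for every Riemannian metric. If the fundamental group acts on an $\R$-tree without a fixed point, then every metric on every blow-up carries one. Otherwise, after sufficiently many blow-ups, there is an open set of metrics that carry none, whatever the singular set. No blow-up is needed if the manifold has a handle decomposition without 1-handles. For all these metrics the $SO(3)$ Kapustin--Witten moduli spaces are compact up to bubbling.
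\end{abstract}

\end{frontmatter}

\section{Introduction}

A $\Z_2$-harmonic 1-form is a harmonic 1-form that is only defined up to sign. Precisely, let $(M,g)$ be a Riemannian manifold and let $v$ be a continuous section of $T^*M/\pm1$ with zero set $Z$. We call $v$ a \emph{$\Z_2$-harmonic 1-form} if every point outside $Z$ has a neighbourhood on which $v=\pm\omega$, where $\omega$ is smooth and $d\omega=d^*\omega=0$.

Equivalently, $v$ is a harmonic 1-form on $M\setminus Z$, with values in a real Euclidean line bundle, whose norm tends to zero at $Z$. We assume nothing about the regularity of $Z$. The definition therefore covers the forms of Taubes \cite{TaubesZero}, the forms with smooth singular set of Donaldson \cite{Donaldson} and Salm \cite{Salm}, and ordinary harmonic 1-forms.

These objects are the source of non-compactness in complex gauge theory. Taubes showed that they arise as rescaled limits of $PSL_2(\mathbb{C})$-connections on 3-manifolds \cite{Taubes3} and of solutions to the Kapustin--Witten equations on 4-manifolds \cite{Taubes4}. One would like to know when they are forced by the topology of $M$, and when they can be avoided by a good choice of metric.

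If the metric may be chosen freely, there are now many constructions. He and Parker \cite{HeParker} glued examples along connected sums. Salm \cite{Salm} realized any link that carries a suitable line bundle as a singular set, after stabilizing the 3-manifold and stretching a neck. Chen, He and Yan \cite{CHY} developed a surgery theory, which Chen, He and Salm \cite{CHS} used to prescribe singular sets in all dimensions. Chen and He \cite{ChenHe} found examples on every closed oriented 3-manifold, including $S^3$.

Less is known about existence for \emph{every} metric. He, Wentworth and Zhang \cite{HWZ} obtained $\Z_2$-harmonic 1-forms from actions of $\pi_1(M)$ on $\R$-trees, and so proved existence for every metric on reducible and Haken 3-manifolds. Sun \cite{SunSeifert} proved the converse for Seifert fibred spaces and conjectured it for all closed oriented 3-manifolds. To our knowledge, the only vanishing theorems in the literature that allow an arbitrary singular set are Sun's and the one given by the Bochner formula under a sign condition on the Ricci curvature.

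In this paper we prove the converse in dimension four, after stabilizing by blow-ups.

The difficulty is that $Z$ is one of the unknowns. There is no fixed linear operator whose kernel has to vanish, and $Z$ can be very irregular \cite{ChenHe}. Our argument rests on three observations, none of which needs any information about $Z$.
\begin{enumerate}
\item On a 3-manifold with long necks, a form either produces an action of a prescribed quotient of the fundamental group on a tree, or it is transverse to a loop that is trivial in this quotient. By compactness, finitely many loops suffice for all forms.
\item A form that is transverse to a loop cannot extend over a rotationally symmetric 2-handle attached along that loop, however it branches inside the handle.
\item A conformal change of the metric, which is Witten's deformation \cite{Witten}, prevents the remaining handles of index at least two from creating new forms.
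\end{enumerate}
The loops in the first step may be knotted and linked. Blowing up makes them bound disjoint discs. This gives the following result.

\begin{theorem}\label{thm:main}
Let $M$ be a closed, connected, oriented smooth 4-manifold and let $M_k=M\#k\,\CPb$.
\begin{enumerate}
\item If $\pi_1(M)$ acts isometrically on an $\R$-tree without a global fixed point, then for every $k\ge0$ every metric on $M_k$ carries a non-zero $\Z_2$-harmonic 1-form.
\item If $\pi_1(M)$ has no such action, then there is a $k_0$ such that for every $k\ge k_0$ the metrics on $M_k$ that carry no non-zero $\Z_2$-harmonic 1-form make up a non-empty open set.
\end{enumerate}
\end{theorem}

The first part follows from the argument of \cite{HWZ}, and the second part is new. A group without such an action is said to have \emph{property F$\R$}. Finite groups and groups with Kazhdan's property (T) are examples. When there are no 1-handles the third observation is enough by itself.

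\begin{theorem}\label{thm:gsc}
Let $M$ be a closed manifold of dimension $n\ge3$ that has a Morse function without critical points of index one. Then every conformal class on $M$ contains a metric that carries no non-zero $\Z_2$-harmonic 1-form.
\end{theorem}

This applies, for example, to all smooth hypersurfaces in $\mathbb{CP}^3$ and to the elliptic surfaces $E(m)$; see \cite{GS}. Combining both theorems with the work of Taubes gives compactness results in gauge theory.

\begin{corollary}\label{cor:KW}
Equip an oriented 4-manifold with one of the metrics in Theorem \ref{thm:main}(2) or Theorem \ref{thm:gsc}, and fix a principal $SO(3)$-bundle. Then $\|a\|_{L^2}$ is bounded on the set of solutions $(A,a)$ of
$$
(F_A-a\wedge a)^+=0,\qquad (d_Aa)^-=0,\qquad d_A^*a=0.
$$
Every sequence of solutions has a subsequence that converges, up to gauge, away from finitely many points.
\end{corollary}

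Several ideas in the proof come from elsewhere. Controlling a kernel by attaching thin handles goes back to Gromov and Lawson \cite{GL} and to Ammann, Dahl and Humbert \cite{ADH}. The use of long toral necks follows \cite{Salm}. The recurrence argument is Calabi's \cite{Calabi}, and \cite{CHY} contains a two-valued version of his theory. Leaf spaces of $\Z_2$-harmonic 1-forms were introduced in \cite{HWZ}, and our regularity estimate is due to Li, Parise and Zhang \cite{LPZ}.

We do not know whether one can always take $k_0=0$, and we do not settle Sun's conjecture. In both problems the obstacle for our method is that the discs bounded by different loops may have to intersect. By Theorem \ref{thm:gsc}, a simply connected 4-manifold for which blow-ups are necessary would have no handle decomposition without 1-handles.

\section{Regularity estimates}

From now on a \emph{form} is a $\Z_2$-harmonic 1-form on a manifold of dimension $n\ge3$, and $\Delta=\dv\nabla$. Expressions such as $|v|$, $v\otimes v$ and $|v(X)|$ do not depend on the choice of sign. We set $\nabla v=0$ on $Z$. Sobolev sections of $T^*M/\pm1$ are two-valued maps in the sense of \cite{DLS}.

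\subsection{Compactness}

\begin{lemma}\label{lem:identities}
Every form $v$ lies in $W^{1,2}_{\mathrm{loc}}$. For compactly supported Lipschitz functions $\chi$,
\begin{equation}\label{eq:cacc}
\int\chi^2|\nabla v|^2\le C\int(|\nabla\chi|^2+\chi^2)|v|^2,
\end{equation}
where $C$ depends only on a lower bound for $\Ric$. In the sense of distributions,
\begin{equation}\label{eq:identities}
\tfrac12\Delta|v|^2=|\nabla v|^2+\Ric(v,v),\qquad \dv\big(v\otimes v-\tfrac12|v|^2g\big)=0.
\end{equation}
If $X$ is a Killing field and $w=|v(X)|$, then $w$ is subharmonic and $\frac12\Delta w^2=|\nabla w|^2$.
\end{lemma}

\begin{proof}
Outside $Z$ the identities \eqref{eq:identities} are standard. Moreover $\omega(X)$ is harmonic there, because $d(\omega(X))=\mathcal L_X\omega$ is coclosed. So $w$ is continuous and is harmonic where it is positive, which makes it subharmonic.

Let $\eta_\delta=\eta(|v|/\delta)$, where $\eta$ is non-decreasing, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Multiply the Bochner formula by $\chi^2\eta_\delta$ and integrate by parts. The term containing $\nabla\eta_\delta$ has a favourable sign, and $\delta\to0$ gives \eqref{eq:cacc}. Now $|v||\nabla\eta_\delta|\le C|\nabla v|$, and the left-hand side is supported in $\{0<|v|\le2\delta\}$. Hence it tends to zero in $L^2_{\mathrm{loc}}$. It follows that $v\in W^{1,2}_{\mathrm{loc}}$, and that the errors caused by inserting $\eta_\delta$ into the three identities tend to zero.
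\end{proof}

The next result is proved in \cite[Section 2]{LPZ}. We repeat the argument, because we need the constant to depend only on a Lipschitz bound for the metric.

\begin{proposition}\label{prop:holder}
Let $g$ be a smooth metric on the unit ball $B_1\subset\R^n$ with $K^{-1}\le g\le K$ and $|\del g|\le K$. Let $v$ be a $W^{1,2}$ section of $T^*B_1/\pm1$ with $dv=0$ and $d^*v=0$ almost everywhere. Then $v$ is a form, and
$$
\|v\|_{C^{\alpha}(B_{1/2})}\le C\|v\|_{L^2(B_1)},
$$
where $\alpha=\alpha(n)>0$ and $C=C(n,K)$.
\end{proposition}

\begin{proof}
Fix a point of $B_{1/2}$. After an affine change of coordinates it is the origin and $g$ is Euclidean there. In this proof $\nabla$ and $D=d+d^*$ are the Euclidean operators, so that $|Dv|\le C(|x||\nabla v|+|v|)$. Let $h$ be any two-valued 1-form of class $W^{1,2}$ and $\chi\in C_c^\infty$. Summing over the two values, the integrated Weitzenb\"ock formula \cite[Section 2.2]{LPZ} reads
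\begin{equation}\label{eq:null}
\int\chi\,(|\nabla h|^2-|Dh|^2)=-\int\langle\nabla\chi,\nabla_hh-(\dv h)h\rangle .
\end{equation}
Write $E(r)=\int_{B_r}|\nabla v|^2$ and $m(r)=\int_{B_r}|v|^2$. Taking $h=v$ in \eqref{eq:null} gives $E(r_0)\le C\|v\|_{L^2}^2$ for a small $r_0=r_0(n,K)$.

By \eqref{eq:null}, the integral of $|\nabla h|^2-|Dh|^2$ over $B_r$ depends only on the trace of $h$. Let $h$ be the Dirichlet minimizer with the same trace as $v$. By \cite[Proposition 3.10]{DLS} there is an $\alpha\in(0,\frac18]$ such that $\int_{B_r}|\nabla h|^2\le rE'(r)/(n-2+4\alpha)$ for almost every $r$. Therefore
$$
E\le\frac{rE'}{n-2+4\alpha}+C(r^2E+m).
$$
The divergence theorem applied to $|v|^2x$ gives $(n-1)m\le rm'+r^2E$. For a large constant $C_1$ and small $r$, the function $e=E+C_1m$ thus satisfies $re'\ge(n-2+2\alpha)e$. Hence $E(r)\le Cr^{n-2+2\alpha}\|v\|_{L^2}^2$, and Morrey's lemma gives the estimate. Outside its zero set $v$ has continuous local branches, and these are smooth by elliptic regularity.
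\end{proof}

\begin{corollary}\label{cor:compact}
Let $g_i$ be metrics with locally bounded first derivatives that converge locally uniformly to a smooth metric $g$. Let $v_i$ be a form for $g_i$, and assume that the $v_i$ are locally bounded in $L^2$. Then a subsequence converges locally uniformly to a form for $g$.
\end{corollary}

\begin{proof}
Apply the Arzel\`a--Ascoli theorem. Where the limit is non-zero, local branches converge uniformly and the equations pass to the limit weakly.
\end{proof}

In particular, on a closed manifold the forms with $\sup|v|=1$ make up a compact set, and the set of metrics without non-zero forms is open.

\subsection{Killing fields}

The following lemma will be used to destroy forms. It says that a form cannot branch inside a region if a Killing field is transverse to it along the boundary.

\begin{lemma}\label{lem:flux}
Let $\Omega$ be a compact, connected, oriented domain with non-empty boundary. Let $v$ be a form and $X$ a Killing field, both defined near $\Omega$. If $v(X)$ has no zeros on $\del\Omega$, then it has no zeros in $\Omega$.
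\end{lemma}

\begin{proof}
Near $\del\Omega$, choose the branch $\omega$ for which $w=|v(X)|$ equals $\omega(X)$. By Lemma \ref{lem:identities}, $\Delta w$ is a non-negative measure. Its mass in $\Omega$ is
$$
\int_{\del\Omega}*dw=\int_{\del\Omega}*\mathcal L_X\omega=\int_{\del\Omega}\mathcal L_X{*\omega}=\int_{\del\Omega}d(\iota_X{*\omega})=0 .
$$
So $w$ is harmonic in $\Omega$, and it is positive by the minimum principle.
\end{proof}

We also need to control the one direction that Killing fields do not see. Let $l\ge1$ and equip $D^2\times S^l$ with a smooth metric
\begin{equation}\label{eq:warped}
dy^2+a(y)^2d\theta^2+b(y)^2g_{S^l},
\end{equation}
where $y\ge0$ is the radial coordinate on $D^2$, $a(0)=0$, and both $a$ and $b$ are non-decreasing. For a form $v$, let $U(y)$, $A(y)$ and $B(y)$ be the averages, over the level set of $y$, of the squared lengths of its components along $\del_y$, $S^1$ and $S^l$.

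\begin{lemma}\label{lem:rellich}
For every $y>0$ we have $U\le A+B$.
\end{lemma}

\begin{proof}
Put $\sigma=ab^l$ and $P=U-A-B$. Testing the second identity in \eqref{eq:identities} against vector fields $\chi(y)\del_y$ gives
$$
(\sigma P)'=2\sigma\Big(\frac{a'}aA+\frac{b'}bB\Big)-\sigma'(U+A+B).
$$
Since $\sigma'/\sigma=a'/a+lb'/b$, we obtain
$$
(\sigma^2P)'=2\sigma^2\Big(\Big(\frac{a'}a-\frac{\sigma'}\sigma\Big)A+\Big(\frac{b'}b-\frac{\sigma'}\sigma\Big)B\Big)\le0 .
$$
The lemma follows because $\sigma^2P\to0$ as $y\to0$.
\end{proof}

\section{Closed transversals on 3-manifolds with long necks}

A curve $\gamma$ is \emph{transverse} to a form $v$ if $v(\gamma')$ vanishes nowhere. A closed curve with this property is a \emph{closed transversal}.

In this section $Y$ is a closed, connected, oriented 3-manifold and $\mathcal B\subset Y$ is a link. Let $\Gamma$ be the quotient of $\pi_1(Y)$ by the normal subgroup generated by the components of $\mathcal B$. We call a loop \emph{trivial} if it represents the identity in $\Gamma$. Our goal is the following.

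\begin{proposition}\label{prop:transversal}
If $\Gamma$ has property F$\R$, then $Y$ has a metric for which every non-zero form has a trivial closed transversal.
\end{proposition}

\subsection{The model metric}

Let $Y_0$ be the exterior of $\mathcal B$. Fix a metric on $Y_0$ that equals $dt^2+d\theta^2+d\phi^2$ near each boundary torus. Here $\theta$ and $\phi$ have period $2\pi$ and parametrize a meridian and a longitude. To each boundary torus we attach a neck $[0,s]\times T^2$, followed by a solid torus with metric $dy^2+a(y)^2d\theta^2+d\phi^2$. We choose $a$ concave and equal to $1$ near the boundary. The result is a Riemannian manifold $Y_s$ diffeomorphic to $Y$. Attaching $[0,\infty)\times T^2$ instead gives a manifold $Y_\infty\cong Y\setminus\mathcal B$.

\begin{lemma}\label{lem:limit}
Suppose that for every $s$ there is a non-zero form on $Y_s$ without trivial closed transversals. Then $Y_\infty$ carries a non-zero form $v$ without trivial closed transversals, such that $|v|\le Ce^{-t/3}$ on the ends.
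\end{lemma}

\begin{proof}
Let $v_s$ be such a form on $Y_s$, with $\sup|v_s|=1$. The necks and solid tori have $\Ric\ge0$, so $|v_s|$ is subharmonic on them. Its maximum is therefore attained on $Y_0$.

Let $X$ be $\del_\theta$ or $\del_\phi$ and let $w=|v_s(X)|$. The orbits of $X$ in a neck are trivial loops, so $w$ has a zero on each of them. Hence $\int w^2\le4\int|Xw|^2$ on almost every orbit. By Lemma \ref{lem:identities}, the bounded function $h(t)=\int_{\{t\}\times T^2}w^2$ satisfies $h''\ge h/2$. So $h(t)\le Ce^{-t/\sqrt2}$ for $t\le s/2$. Lemma \ref{lem:rellich} gives the same bound for the integral of $|v_s|^2$, and Proposition \ref{prop:holder} then gives $|v_s|\le Ce^{-t/3}$ for $t\le s/2-1$.

By Corollary \ref{cor:compact}, a sequence $v_s$ with $s\to\infty$ converges locally uniformly to a non-zero form $v$ on $Y_\infty$. A closed transversal of $v$ is also one of $v_s$ for large $s$, so it is not trivial.
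\end{proof}

For the rest of this section we fix such a form $v$ and construct from it an action of $\Gamma$ on a tree. By \eqref{eq:cacc}, both $|v|$ and $|\nabla v|$ are integrable on $Y_\infty$.

\subsection{Recurrence}

Let $\hat Y$ be the double cover of $Y_\infty\setminus Z$ on which $v$ has a single-valued branch $\omega$, and let $\iota$ be its deck transformation. A piecewise smooth path $c$ in $\hat Y$ is \emph{positive} if $\omega(c')>0$. After rounding its corners, a closed positive path projects to a closed transversal.

\begin{lemma}\label{lem:recurrence}
Any two points in the same component of $\hat Y$, distinct or not, are joined by a positive path.
\end{lemma}

\begin{proof}
The flow $\Phi_s$ of the vector field dual to $\omega$ preserves volume. Along an orbit we have $|\frac d{ds}\log|v||\le|\nabla v|$. An orbit that ceases to exist in finite time converges to a point of $Z$, so the integral of $|\nabla v|$ along it is infinite. Since $|\nabla v|\in L^1$, Fubini's theorem shows that almost every orbit exists for all time.

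Suppose that $W$ has positive measure and that the sets $\Phi_j(W)$, $j\in\mathbb N$, are disjoint. For almost every $x\in W$, the points $\Phi_j(x)$ then visit each compact subset of $Y_\infty$ only finitely often. So the forward orbit of $x$ has infinite length. But the integral of these lengths over $W$ is at most $\int_{\hat Y}|v|<\infty$. Hence no such $W$ exists, and by Poincar\'e's theorem the recurrent points are dense.

Write $x\prec y$ if there is a positive path from $x$ to $y$. This is an open and transitive relation. Fix $x$ and a small $s>0$. The open set $\{y: y\prec x\prec\Phi_{2s}(y)\}$ contains $\Phi_{-s}(x)$, so it contains a recurrent point $y$. Then $x\prec\Phi_{2s}(y)\prec\Phi_{s'}(y)\prec x$ for some $s'>2s$. Thus $x\prec x$. It follows that ``$x\prec y$ and $y\prec x$'' is an equivalence relation with open classes.
\end{proof}

\subsection{The leaf space}

Let $\tilde Y\to Y_\infty$ be the covering with deck group $\Gamma$, and lift $v$ and $Z$ to it. For a path $c$ in $\tilde Y$ put $\ell(c)=\int|v(c')|$. Let $d(x,y)$ be the infimum of $\ell$ over all paths from $x$ to $y$. This is a continuous $\Gamma$-invariant pseudo-metric.

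Let $P$ be a compact planar surface and $F\colon P\to\tilde Y$ a smooth map. Let $\mu$ be the measure $|F^*v|$ on $\del P$. A \emph{chord} is an arc in $P\setminus F^{-1}(Z)$, with distinct endpoints on $\del P$, along which $F^*v$ vanishes.

\begin{lemma}\label{lem:chords}
Assume that $\int_P|\nabla v|\circ F<\infty$. Then there is a family of disjoint chords whose endpoints form an open subset of $\del P$ of full $\mu$-measure. The involution that exchanges endpoints is smooth and preserves $\mu$.
\end{lemma}

\begin{proof}
Extend $F$ slightly beyond $\del P$ and choose an area form $\mathrm{vol}$ on $P$. On the double cover of $P\setminus F^{-1}(Z)$ define a vector field $\xi$ by $\iota_\xi\mathrm{vol}=F^*\omega$. It preserves area, and its flux through $\del P$ has density $\mu$.

If the density of $\mu$ is positive at $p\in\del P$, then $\xi$ points inward at exactly one lift of $p$. Follow that orbit until it returns to the boundary or ceases to exist, at time $\tau(p)\le\infty$. These orbit segments are disjoint, and the flow carries $\mu\times ds$ to the area measure. So for almost every $p$, both $\tau(p)$ and the integral of $|\nabla v|\circ F$ along the segment are finite. Since $|\frac d{ds}\log|v||\le C|\nabla v|$, such a segment stays away from $F^{-1}(Z)$ and ends on the boundary.

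Suppose that the segment is tangent to the boundary at its end. A primitive of $F^*\omega$ near the segment then takes at $p$ a critical value of its restriction to $\del P$ near that end. By Sard's theorem these $p$ form a null set. The remaining points form an open set, on which the endpoint map is a local diffeomorphism preserving $\mu$.

The deck transformation reverses $\xi$ and has no fixed points. So no segment meets its own image under it, and the projections of two segments are either equal or disjoint. These projections are the required chords.
\end{proof}

\begin{lemma}\label{lem:leaf}
The pseudo-metric $d$ has the following properties.
\begin{enumerate}
\item For any four points, writing $d_{ij}=d(x_i,x_j)$,
$$
d_{13}+d_{24}\le\max(d_{12}+d_{34},\ d_{23}+d_{41}).
$$
\item If $c$ is a path from $x$ to $y$ that is transverse to $v$, then $d(x,y)=\ell(c)$.
\end{enumerate}
\end{lemma}

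\begin{proof}
\textit{Step 1: filling a loop.} The kernel of $\pi_1(Y_\infty)\to\Gamma$ is normally generated by the meridians and longitudes. Every loop in $\tilde Y$ is therefore the outer boundary of a smooth map $F\colon P\to\tilde Y$ whose inner boundary curves are lifts of $\theta$-circles and $\phi$-circles. Given $\epsilon>0$, we slide these circles along the ends until their total $\ell$-length is less than $\epsilon$.

Choose finitely many compactly supported vector fields that span the tangent spaces along $F(P)$. Their flows give diffeomorphisms $\Psi_z$, for small $z\in\R^N$, such that $z\mapsto\Psi_z(F(p))$ is a submersion for every $p$. By Fubini's theorem $\Psi_z\circ F$ satisfies the hypothesis of Lemma \ref{lem:chords} for almost every $z$. Lengths and distances vary continuously with $z$, and transversality is an open condition. So we may assume that $F$ itself satisfies that hypothesis.

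Call a chord \emph{outer} if both of its endpoints lie on the outer circle. The points of this circle that do not lie on outer chords have measure less than $\epsilon$. Since $P$ is planar, the endpoints of two outer chords never interlace.

\textit{Step 2: the four-point condition.} For $p,q$ on the outer circle, let $\delta(p,q)$ be the measure of the set of outer chords that separate $p$ from $q$. It is at most the $\ell$-length of either arc between $p$ and $q$. We claim that
\begin{equation}\label{eq:jump}
d(F(p),F(q))\le\delta(p,q)+\epsilon .
\end{equation}
Let $I$ be one of the two arcs. The chords with both endpoints in the interior of $I$ cut off subarcs of $I$, any two of which are nested or disjoint. The endpoint map is continuous on an open set, so the interiors of these subarcs cover all of their endpoints. Hence finitely many disjoint subarcs cover all of these endpoints except for a set of arbitrarily small measure. Replacing each of them by its chord, which has $\ell$-length zero, proves \eqref{eq:jump}.

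Now take a loop through $x_1,x_2,x_3,x_4$ whose four sides nearly realize $d$, and define $\delta_{ij}$ accordingly. Let $\sigma$ be the measure of the chords that join adjacent sides. Let $\sigma'$ and $\sigma''$ be the measures of the chords that join the two pairs of opposite sides. Then $\delta_{13}+\delta_{24}=\sigma+2\sigma'+2\sigma''$, while $\delta_{12}+\delta_{34}$ and $\delta_{23}+\delta_{41}$ are $\sigma+2\sigma'$ and $\sigma+2\sigma''$. Chords do not cross, so $\sigma'\sigma''=0$. Thus $\delta$ satisfies the inequality in (1) with equality. By \eqref{eq:jump}, letting $\epsilon\to0$ proves (1).

\textit{Step 3: transversals minimize.} Suppose that $c_1$ is a path from $x$ to $y$ with $\ell(c_1)<\ell(c)$. Apply Step 1 to the loop formed by $c$ and $c_1$, with $\epsilon<\ell(c)-\ell(c_1)$. The endpoint map preserves $\mu$, so some chord has both endpoints on $c$. This chord and the part of $c$ between its endpoints form a loop in $\tilde Y\setminus Z$.

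Project this loop to $Y_\infty$ and lift it to a path $m$ in $\hat Y$ that starts at a point $\hat x$. We can arrange that $m$ is a positive path followed by a path along which $\omega$ vanishes. The local flow of the vector field dual to $\omega/|\omega|^2$ preserves $\omega$. Moving $m(s)$ along it for a small time $h(s)$ adds $h'(s)$ to $\omega(m'(s))$. Choose $h$ to vanish at the endpoints, to decrease slowly on the first part and to increase on the second. This deforms $m$ into a positive path with the same endpoints, and its projection is still a trivial loop.

If $m$ ends at $\hat x$, we have found a trivial closed transversal. Otherwise it ends at $\iota\hat x$. By Lemma \ref{lem:recurrence} there is then a positive path $p$ from $\iota\hat x$ to $\hat x$. The path $\bar p=\iota\circ p^{-1}$ is also positive and also runs from $\iota\hat x$ to $\hat x$. So $m\,p\,m\,\bar p$ is a closed positive path. Its class in $\Gamma$ is $[m][p][m][p]^{-1}=1$. In both cases we contradict the choice of $v$.
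\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transversal}]
Suppose that no $Y_s$ has the required property, and let $v$ be given by Lemma \ref{lem:limit}. The metric quotient $\mathcal T$ of $(\tilde Y,d)$ is path-connected and satisfies the four-point condition. It is therefore an $\R$-tree \cite[Chapter 2]{Chiswell}, and $\Gamma$ acts on it by isometries.

By Lemma \ref{lem:recurrence}, $v$ has a closed transversal $c$. Let $\gamma\in\Gamma$ be its class. The iterates of $c$ lift to transverse paths in $\tilde Y$, so Lemma \ref{lem:leaf}(2) gives $d(x,\gamma^jx)=j\,\ell(c)$ for a suitable $x$ and all $j\ge1$. Thus $\Gamma$ has an unbounded orbit in $\mathcal T$ and no fixed point. This contradicts property F$\R$.
\end{proof}

\section{Attaching 2-handles}

Let $H$ be a compact manifold with boundary, with a metric that extends smoothly to the double $DH$ by reflection. A \emph{Neumann form} on $H$ is a form on $DH$ whose normal component vanishes along $\del H$.

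\begin{proposition}\label{prop:handles}
Let $(Y,g)$ be a closed, connected, oriented Riemannian 3-manifold and $L\subset Y$ a link. Assume that every non-zero form on $Y$ is transverse to at least one component of $L$. Let $H$ be obtained from $Y\times[0,1]$ by attaching 2-handles along $L\times\{1\}$, with any framings. Then $H$ has a metric, which is a product near $\del H$, without non-zero Neumann forms.
\end{proposition}

\begin{proof}
\textit{Step 1: the metric.} Near a component of $L$ choose Fermi coordinates $(\theta,x)\in S^1\times\R^2$ that induce the given framing, with $\theta$ proportional to arc length. Then $g=g_0+O(|x|)$, where $g_0=a_0^2d\theta^2+|dx|^2$. For a fixed cutoff function $\chi$, the metrics $g+\chi(|x|/\delta)(g_0-g)$ converge uniformly to $g$ as $\delta\to0$, with bounded first derivatives. By Corollary \ref{cor:compact} they satisfy our hypothesis when $\delta$ is small. So we may assume that $g=g_0$ near $L$.

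The double of $Y\times[0,1]$ is $Y\times S^1$. In it, each component of $L\times\{1\}$ has a neighbourhood $\{\rho<2r\}$ with the flat metric
$$
a_0^2d\theta^2+d\rho^2+\rho^2g_{S^2}.
$$
For $\epsilon<r/2$, replace $\{\rho\le\epsilon\}$ by $D^2\times S^2$ with a metric of the type \eqref{eq:warped}. We choose it so that $a$ and $b$ continue smoothly as $a_0$ and $\rho$. The reflection of $Y\times S^1$ extends by a reflection of $S^2$. The result is $DH$, with a metric $g_\epsilon$ that is invariant under the reflection. Let $\Omega$ be one of the regions $D^2\times S^2$ enclosed by $\{\rho=r\}$.

We claim that $g_\epsilon$ has no non-zero Neumann forms when $\epsilon$ is small.

\textit{Step 2: estimates on a handle.} Let $v$ be a form for $g_\epsilon$ with $|v|\le1$ outside the interiors of the regions $\Omega$. Let $X_1,X_2,X_3$ be the standard rotation fields of $S^2$, and let $\beta$ be the component of $v$ along $S^2$. The function $\psi=(\sum_jv(X_j)^2)^{1/2}=b|\beta|$ is subharmonic on $\Omega$, and so is $|v(\del_\theta)|$. Therefore
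\begin{equation}\label{eq:max}
|v(\del_\theta)|\le a_0\quad\text{and}\quad\psi\le r\quad\text{on }\Omega .
\end{equation}

On the flat region $\epsilon\le\rho\le r$ we can improve the bound on $\psi$. Let $x\in\R^3$ be the normal coordinate and let $\omega_x$ be the $\R^3$-component of a local branch of $v$. The vector $W=x\times\omega_x$ has harmonic components, and $|W|=\psi$. At a point where $\psi>0$, choose an orthonormal frame with $x=\rho e_0$ and $\beta=|\beta|e_1$. Then $W\perp e_0$, while the $e_0$-component of
$$
\del_{e_2}W=e_2\times\omega_x+x\times\del_{e_2}\omega_x
$$
is $\pm|\beta|$. Hence
$$
\psi\Delta\psi=|\nabla W|^2-|\nabla\psi|^2\ge|\beta|^2=\rho^{-2}\psi^2 .
$$
Both $\rho^{3/5}$ and $\rho^{-1}$ are supersolutions of $\Delta-\rho^{-2}$. By the maximum principle, $\psi\le r\big((\rho/r)^{3/5}+\epsilon/\rho\big)$. Together with \eqref{eq:max} and Lemma \ref{lem:rellich}, this bounds the average of $|v|^2$ over each level set of $\rho$ in $[\epsilon,r]$ by
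\begin{equation}\label{eq:slice}
C\big(\rho^{-4/5}+\epsilon^2\rho^{-4}\big),
\end{equation}
where $C$ is independent of $\epsilon$. The maximum principle and Lemma \ref{lem:rellich} also show that $v$ vanishes on $\Omega$ if it vanishes on $\del\Omega$.

\textit{Step 3: the limit.} Suppose that $v_i$ is a non-zero Neumann form for $g_{\epsilon_i}$, with $\epsilon_i\to0$. By Step 2 we can normalize it so that the maximum of $|v_i|$ outside the interiors of the regions $\Omega$ is $1$. By \eqref{eq:slice} and Corollary \ref{cor:compact}, a subsequence converges locally uniformly to a non-zero form $v$ on the complement of $L\times\{1\}$ in $Y\times S^1$.

The bound \eqref{eq:slice} shows that $\rho^{-2}|v|^2$ is integrable. Apply \eqref{eq:cacc} with cutoff functions that vanish near $\rho=0$ and satisfy $|\nabla\chi|\le C/\rho$. This shows that $v\in W^{1,2}(Y\times S^1)$. By Proposition \ref{prop:holder}, $v$ is a form on all of $Y\times S^1$.

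Let $t$ be the coordinate on the second factor. The function $|v(\del_t)|$ is subharmonic on a closed manifold, and it vanishes on $Y\times\{0\}$. So it vanishes identically. Since $v$ is closed, it is then the pullback of a non-zero form on $Y$. By assumption, $v(\del_\theta)$ has no zeros on some component of $L\times\{1\}$. Hence it has no zeros on a nearby level set $\{\rho=r'\}$, and the same is true of $v_i(\del_\theta)$ for large $i$.

This level set bounds a copy of $D^2\times S^2$ on which $\del_\theta$ is a Killing field for $g_{\epsilon_i}$. By Lemma \ref{lem:flux}, $v_i(\del_\theta)$ has no zeros there. This is impossible, because $\del_\theta$ vanishes on $\{0\}\times S^2$. The claim follows.

\textit{Step 4: the boundary.} Fix a small $\epsilon$. Near $\del H$ the metric is $dy^2+h_y$, with $h_y$ even in $y$. Interpolate between $h_0$ and $h_y$ on a collar of width $\delta$. As $\delta\to0$ these metrics converge to $g_\epsilon$ in $C^1$. By Corollary \ref{cor:compact} they have no non-zero Neumann forms when $\delta$ is small.
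\end{proof}

\section{The Witten deformation}

Let $(M,g)$ be a closed manifold of dimension $n\ge3$ and let $f\colon M\to\R$ be smooth. For $T>0$ consider the metric and the measure
$$
g_T=e^{-4Tf/(n-2)}g,\qquad d\mu=e^{-2Tf}\,d\mathrm{vol}_g .
$$
In this section all norms and derivatives refer to $g$. A 1-form is harmonic for $g_T$ if and only if it is closed and its divergence with respect to $\mu$ vanishes. For such 1-forms the Bochner formula holds with the weighted Laplacian and with $\Ric+2T\Hess f$ in place of $\Ric$. Define
$$
Q(\zeta)=\int\big(|\nabla\zeta|^2+2T\Hess f(\zeta,\zeta)+\Ric(\zeta,\zeta)\big)\,d\mu .
$$
Using the cutoff functions of Lemma \ref{lem:identities}, every form $v$ for $g_T$ satisfies
\begin{equation}\label{eq:localize}
Q(\chi v)=\int|\nabla\chi|^2|v|^2\,d\mu
\end{equation}
for all smooth functions $\chi$.

Witten \cite{Witten} observed that harmonic 1-forms for this deformation concentrate at the critical points of index one. The point of the next lemma is that a scalar inequality is enough to see this, so the sign ambiguity and the singular set play no role.

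\begin{lemma}\label{lem:witten}
Let $K\subset M$ be a compact set on which all critical points of $f$ are non-degenerate and have index different from one. There is a $c>0$ such that, for all large $T$,
$$
Q(\zeta)\ge cT\int|\zeta|^2\,d\mu
$$
for every $W^{1,2}$ section $\zeta$ of $T^*M/\pm1$ that is supported in $K$.
\end{lemma}

\begin{proof}
Let $u=|\zeta|$ and let $\kappa(x)$ be the smallest eigenvalue of $\Hess f$ at $x$. For any vector field $\xi$, Kato's inequality and the expansion of $\int|\nabla u-Tu\xi|^2d\mu\ge0$ give
$$
Q(\zeta)\ge\int\Big(T^2\big(2\,df(\xi)-|\xi|^2\big)+T(2\kappa-\dv\xi)-C\Big)u^2\,d\mu .
$$
It suffices to find $\xi$ such that $2\,df(\xi)>|\xi|^2$ at the regular points in $K$, while $\xi=0$ and $2\kappa>\dv\xi$ at the critical points.

Near a critical point, take normal coordinates that diagonalize $\Hess f$, with eigenvalues $\kappa_j$. Let $\xi=\sum_jc_jx_j\del_j$, where $c_j$ lies strictly between $0$ and $2\kappa_j$. Then the first condition holds in a punctured neighbourhood. Choose $c_j$ close to $0$ if $\kappa_j>0$, and close to $2\kappa_j$ if $\kappa_j<0$. At the critical point $2\kappa-\dv\xi$ is then close to
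$$
2\min_j\kappa_j+2\sum_{\kappa_j<0}|\kappa_j| ,
$$
which is positive unless exactly one $\kappa_j$ is negative. The first condition is convex in $\xi$ and holds for $\xi=\nabla f$. So a partition of unity gives a global vector field.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gsc}]
Let $g$ be any metric and $f$ a Morse function without critical points of index one. If $v$ is a form for $g_T$, then $Q(v)=0$ by \eqref{eq:localize}. For large $T$, Lemma \ref{lem:witten} with $K=M$ gives $v=0$.
\end{proof}

For Theorem \ref{thm:main} we need a relative version.

\begin{proposition}\label{prop:relative}
Let $M$ be a closed manifold that is obtained from a compact submanifold $H$ of codimension zero by attaching handles of index at least two. Assume that $H$ has a metric, which is a product near $\del H$, without non-zero Neumann forms. Then $M$ has a metric without non-zero forms.
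\end{proposition}

\begin{proof}
Extend the metric to a metric $g$ on $M$ that equals $dy^2+h$ on a two-sided collar of $\del H$, with $y>0$ outside $H$. The handle decomposition gives a Morse function $u>0$ on $M\setminus H$ that equals $y$ near $\del H$ and has only critical points of index at least two. Put $f=e^{-1/u}$ outside $H$ and $f=0$ on $H$. Choose $y_1>0$ so small that $f=e^{-1/y}$ and $f''>0$ for $0<y\le2y_1$. Write $H_\delta=H\cup\{0\le y\le\delta\}$.

Suppose that there are forms $v_T$ for $g_T$, with $T\to\infty$ along a sequence and $\int|v_T|^2d\mu=1$. Applying \eqref{eq:localize} and Lemma \ref{lem:witten} to a cutoff function supported outside $H_{\delta/2}$ gives
\begin{equation}\label{eq:outside}
\int_{M\setminus H_\delta}|v_T|^2\,d\mu\le C_\delta/T .
\end{equation}
On $H_{2y_1}$ we have $\Hess f=f''dy^2\ge0$. Applying \eqref{eq:localize} to a cutoff function supported there gives
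\begin{equation}\label{eq:inside}
\int_{H_{y_1}}\big(|\nabla v_T|^2+2Tf''\,v_T(\del_y)^2\big)\,d\mu\le C .
\end{equation}
In particular $v_T$ is bounded in $W^{1,2}(H)$, and so $|v_T|$ is bounded in $L^2(\del H)$.

We first show that the mass of $v_T$ concentrates on $H$. The weight $e^{-2Tf}$ is at most $1$ and is decreasing in $y$. Integrating along the lines in the $y$-direction therefore gives, for $\delta\le y_1$,
$$
\int_{H_\delta\setminus H}|v_T|^2\,d\mu\le2\delta\int_{\del H}|v_T|^2+\delta^2\int_{H_\delta}|\nabla v_T|^2\,d\mu\le C\delta .
$$
Together with \eqref{eq:outside}, this shows that $\|v_T\|_{L^2(H)}\to1$.

Next we show that the normal component $w=|v_T(\del_y)|$ tends to zero on $\del H$. Define $y_T$ by $Tf(y_T)=1$, so that $y_T\to0$. On $[0,y_T]$ the weight is at least $e^{-2}$, and by convexity
$$
\int_0^{y_T}Tf''\,dy=Tf'(y_T)\ge1/y_T .
$$
For $y\le y_T$ we have $w(0)^2\le2w(y)^2+2y_T\int_0^{y_T}|\del_yw|^2$. Average this inequality with respect to $Tf''dy$, integrate over $\del H$ and use \eqref{eq:inside}. The result is $\int_{\del H}w^2\le Cy_T\to0$.

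Since $g_T=g$ on $H$, Corollary \ref{cor:compact} gives a subsequence that converges locally uniformly to a form $v$ on the interior of $H$. The bounds above show that $v\in W^{1,2}(H)$, that $\|v\|_{L^2(H)}=1$, and that the normal component of $v$ has zero trace. So $v$ and its mirror image have the same trace on $\del H$. Together they define a $W^{1,2}$ section on $DH$ that is closed and coclosed almost everywhere. By Proposition \ref{prop:holder} this is a non-zero Neumann form, which is a contradiction. Hence $g_T$ has no non-zero forms when $T$ is large.
\end{proof}

\section{Proof of the main theorem}

Let $M$ be as in Theorem \ref{thm:main}. Choose a handle decomposition with one 0-handle and one 4-handle. Let $X$ be the union of the handles of index at most two, and let $Y=\del X$. Then $Y$ is connected, and the closure of $M\setminus X$ is built on $Y$ from 3-handles and a 4-handle.

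Turned upside down, $X$ is built on $Y$ from 2-handles along a link $\mathcal B\subset Y$, followed by 3-handles and a 4-handle. The quotient of $\pi_1(Y)$ by the components of $\mathcal B$ is therefore $\Gamma=\pi_1(X)=\pi_1(M)$. The following lemma is the only place where we blow up.

\begin{lemma}\label{lem:kirby}
Let $L\subset Y$ be a link whose components are trivial in $\Gamma$. For all sufficiently large $k$, the manifold $X\#k\,\CPb$ can be built on $Y$ by attaching 2-handles along $L$, with some framings, followed by handles of index at least two.
\end{lemma}

\begin{proof}
We use standard handle moves \cite[Chapter 5]{GS}. For each component of $L$, introduce a cancelling pair of a 2-handle and a 3-handle. The new 2-handle is attached along an unknot. Sliding it over the handles along $\mathcal B$ multiplies its homotopy class in $Y$ by arbitrary conjugates of the components of $\mathcal B$ and their inverses. So we can arrange that the new 2-handles are attached along a link $L'$ that is homotopic to $L$.

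The link $L$ is obtained from $L'$ by ambient isotopies of $Y$ and finitely many crossing changes. Each crossing change takes place in a ball that we may take to be disjoint from the other attaching circles. It is a full twist on two strands, and this twist is left-handed or right-handed according to which of the two crossing circles is used. For one of the two choices, the twist is produced by blowing up with $\CPb$ and sliding both strands over the new 2-handle.

After finitely many blow-ups, $L$ is thus a sublink of the attaching link of the 2-handles, and we attach its handles first. Every further blow-up adds one more 2-handle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Give $Y$ the metric of Proposition \ref{prop:transversal}. Every form with $\sup|v|=1$ has a trivial closed transversal, and this loop is also transverse to all nearby forms. By Corollary \ref{cor:compact} there are finitely many trivial loops $\gamma_j$ and a constant $c>0$ such that each of these forms satisfies $|v(\gamma_j')|\ge c$ along some $\gamma_j$. After a $C^1$-small perturbation the loops form a link $L$, and every non-zero form is still transverse to one of its components.

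Let $k$ be large enough for Lemma \ref{lem:kirby}. Then $M_k$ contains the submanifold $H$ that consists of a collar $Y\times[0,1]$ and the 2-handles along $L\times\{1\}$. Moreover, $M_k$ is obtained from $H$ by attaching handles of index at least two. By Proposition \ref{prop:handles}, $H$ has a metric without non-zero Neumann forms. By Proposition \ref{prop:relative}, $M_k$ has a metric without non-zero forms. The set of such metrics is open by Corollary \ref{cor:compact}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
We recall the argument of \cite{HWZ}, which does not depend on the dimension. Fix a metric on $M_k$. If $b_1(M)>0$, Hodge theory gives a non-zero form. So assume that $b_1(M)=0$, and let $\Gamma=\pi_1(M_k)$ act on an $\R$-tree without a global fixed point. As $\Gamma$ is finitely generated, some element has positive translation length, and we may assume that the tree is complete. The action fixes no end. Otherwise the Busemann homomorphism $\Gamma\to\R$ would vanish, and the generators would fix a common ray.

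By Korevaar and Schoen \cite{KS}, an action on a complete $\R$-tree that fixes no end admits an equivariant, locally Lipschitz harmonic map $u$ from the universal cover. This map is not constant. By Gromov and Schoen \cite{GromovSchoen} and Sun \cite{SunTrees}, it has order at least one at every point. Near a point of order one it takes values in a segment, and it is a harmonic function with non-zero differential. At a point $x$ of higher order, $r^{-4}\int_{B_r(x)}|\nabla u|^2\to0$, and the gradient estimate shows that $|\nabla u|$ tends to zero at $x$. So $\pm du$, extended by zero, is continuous and descends to a non-zero form on $M_k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:KW}]
Taubes \cite{Taubes4} proved the following alternative for a sequence of solutions $(A_i,a_i)$ on a fixed bundle. If $\|a_i\|_{L^2}$ is bounded, a subsequence converges up to gauge away from finitely many points. If $\|a_i\|_{L^2}\to\infty$, a subsequence of $a_i/\|a_i\|_{L^2}$ determines a non-zero $\Z_2$-harmonic 1-form. For our metrics the second case cannot occur.
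\end{proof}

\end{document}
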